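\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\tC}{\widetilde C}
\newcommand{\ts}{\widetilde\sigma}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}

\noindent{\large\bf Curves on products of modular curves, and a sharp
Frey--Mazur theorem over function fields}

\addtocounter{section}{-1}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\section{INTRODUCTION}

\subsection{Statement of results}
Throughout, $p$ is an odd prime, $k$ is an algebraically closed field of
characteristic $0$ or $p$, and all levels are prime to $p$. For a congruence
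subgroup $\Gamma$ of index $D_\Gamma$ in $PSL_2(\Z)$, write $X_\Gamma$ for its
modular curve over $k$. Call an irreducible curve in
$X_\Gamma\times X_{\Gamma'}$ {\bf special} if it is a fiber of a projection, or
if the two elliptic curves attached to its generic point are geometrically
isogenous. The curves of the second kind are the components of Hecke
correspondences.

\begin{thm}\label{main}
There is a constant $c_p>0$, depending only on $p$, such that every irreducible
curve $C\subset X_\Gamma\times X_{\Gamma'}$ which is not special satisfies
$$\deg(C\to X_{\Gamma'})\ \geq\ c_p\,D_\Gamma .$$
In characteristic $0$ one can take $c_p=p^{-603}$.
\end{thm}

The main application is the Frey--Mazur conjecture over function fields, with
the best possible exponent.

\begin{thm}\label{fm}
There is a constant $C_p$ with the following property. Let $B$ be a smooth
projective curve of genus $g$ over $k$. Let $E,E'$ be non-isotrivial elliptic
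curves over $k(B)$ which are not geometrically isogenous. If $p\nmid N$ and
$E[N]\cong E'[N]$ as Galois modules, then
$$N^3\ \leq\ C_p\,(g+1).$$
\end{thm}

Both bounds are attained, up to the constants, at every level
(\S\ref{sharp}).

\subsection{Remarks}
Abramovich \cite{A} proved that the complex gonality of $X_\Gamma$ is at least
$7D_\Gamma/800$. Apart from the constant, this is the case of Theorem
\ref{main} in which $X_{\Gamma'}$ is the $j$-line and $C$ is the graph of a
rational function, normalized to have a pole outside the cusps. So the linear
bound for functions extends to all correspondences, and the special ones are the
only exceptions. Our constant is far smaller than his, and it depends on $p$.

Theorem \ref{fm} makes no assumption on the reduction of $E$ and $E'$. By
extension of constants it applies to global function fields of odd
characteristic. In characteristic $0$ the proof gives $C_p=p^{O(1)}$, and $p$ is
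at our disposal. There we get $N^3=O(g+1)$ for prime powers $N$, and
$N^3\leq (g+1)(\log N)^{O(1)}$ for all $N\geq3$, with absolute constants.

The closest earlier result is that of Bakker and Tsimerman \cite{BT}. In
characteristic $0$, and for prime $N$, they bound $N$ in terms of the gonality
of $B$ by means of hyperbolic geometry. Their theorem states no rate of growth.
Theorem \ref{fm} does not contain it, since we use the genus. In arbitrary
characteristic, Sajadi \cite{Sa} bounds $N$ in terms of the genus and the
characteristic when $E$ and $E'$ are semistable. Cojocaru and Saia \cite{CS}
prove an effective surjectivity theorem for products of elliptic curves over
certain function fields of characteristic $0$; compare Corollary \ref{index}.

The proof of Theorem \ref{main} starts in characteristic $p$. Modular curves
have so many supersingular points that the Hodge index inequality is almost an
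equality on the Frobenius translates of a curve of small degree. This forces
the curve to be defined over $\F_{p^2}$, to be almost unramified over both
factors, and almost to preserve the supersingular locus. In characteristic $0$
we deduce that the curve commutes with a Hecke operator. In characteristic $p$
we show that its two Serre--Tate parameters are proportional, one $p$-adic digit
at a time.

\subsection{Acknowledgements}
Several ideas are borrowed. Bounding gonality with supersingular points goes
back to Ogg \cite{Og}; see also \cite{Po}. That modular curves attain the
Drinfeld--Vl\u adu\c t bound \cite{DV} is due to Ihara \cite{Ih2} and to
Tsfasman, Vl\u adu\c t and Zink \cite{TVZ}. The computation in \S\ref{frob}
adapts the proof of that bound, in the intersection-theoretic form of Hallouin
and Perret \cite{HP}. Playing Hecke stability against large monodromy, as in
\S\ref{zero}, is Edixhoven's method \cite{Ed}. The form $(\dlog q)^{p-1}$ is
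Ihara's differential \cite{Ih1}. The double use of the Riemann--Hurwitz formula
in \S\ref{pfm} follows \cite{BT}.

\section{Setup and proof}

\subsection{Modular curves}
We use \cite{KM} for standard facts. Fix $N\geq12$ prime to $p$. Let $X=X(N)$ be
the compactified moduli curve of elliptic curves with a level $N$ structure of
fixed Weil pairing. It is Galois over the $j$-line, with group
$G=SL_2(\Z/N)/\pm1$. Let $\lambda$ be the degree of the Hodge bundle $\omega$,
and $c_\infty$ the number of cusps. Then
$$\lambda=|G|/12\asymp N^3,\qquad c_\infty=12\lambda/N,\qquad
2g_X-2=2\lambda-c_\infty\in[\lambda,2\lambda].$$

For a real divisor $Z$ on a product of two curves, let $d_i(Z)$ be its degree
over the $i$-th factor. By the Hodge index theorem, the form
$$\langle Y,Z\rangle=d_1(Y)d_2(Z)+d_2(Y)d_1(Z)-Y\cdot Z$$
is positive semidefinite. We shall prove the following.

\begin{thm}\label{full}
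There is $c=c(p)\in(0,1)$ such that every non-special irreducible curve
$C\subset X\times X$ has $d_1(C)>c\lambda$ and $d_2(C)>c\lambda$. In
characteristic $0$ one can take $c=p^{-600}$.
\end{thm}

This implies Theorem \ref{main} with $c_p=c/12$. Indeed, take $N$ divisible by
both levels. A component of the preimage of $C$ in $X\times X$ is non-special,
and has $d_2\leq\deg(C\to X_{\Gamma'})\cdot12\lambda/D_\Gamma$.

\subsection{Supersingular points}\label{ss}
In this subsection and the next, $k$ has characteristic $p$. Fix an elliptic
curve $E_0/\F_p$ with trace of Frobenius $0$. Its Frobenius over $\F_{p^2}$ is
$-p$. Regarding level structures as symplectic isomorphisms
$\alpha:E_0[N]\to E[N]$, we obtain models over $\F_p$ of $X$ and of the universal
curve. Let $F:X\to X$ be the resulting Frobenius $k$-morphism, and put
$\phi=F^2$. Thus
$$\phi(E,\alpha)=\bigl(E^{(p^2)},\ (-p)^{-1}F_E^2\circ\alpha\bigr).$$
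Let $S$ be the reduced divisor of supersingular points. It is the divisor of the
Hasse invariant, so $|S|=(p-1)\lambda$. For supersingular $E$ we have
$\ker F_E^2=E[p]$. Hence every point of $S$ is $\F_{p^2}$-rational, and the fiber
of the universal curve there has Frobenius $-p$.

Let $C\subset X\times X$ be irreducible and not a fiber, with normalization
$f=(f_1,f_2):\tC\to X\times X$. Write $f_i=F^{a_i}f_i'$ with $f_i'$ separable. We
call the image $C'$ of $(f_1',f_2')$ the {\bf separable model} of $C$. Its degrees
are at most those of $C$. If $C'$ is special, or is defined over $\F_{p^2}$, then
so is $C$.

\subsection{Frobenius translates}\label{frob}
Suppose that $f_1$ and $f_2$ are separable. Let $e_i=\deg f_i$, and let $r_i$ be
the degree of the different of $f_i$.

\begin{prop}\label{dv}
Let $L\geq200$ be an integer. Assume $e_2\leq e_1$ and $e_2\leq p^{-3L}\lambda$,
and put $\beta=7\lambda e_1/L$. Then:
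\begin{enumerate}
\item each of $r_1$, $r_2$, $c_\infty e_1$, $2\lambda(e_1-e_2)$ is at most
$\beta$;
\item $C$ is defined over $\F_{p^2}$;
\item all but at most $p\beta$ points of $f_2^{-1}(S)$ are $\F_{p^2}$-rational
and lie in $f_1^{-1}(S)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\phi_1=\phi\times1$, $\phi_2=1\times\phi$ and $\Phi_i=p^{-1}\phi_{i*}$. The
maps $\phi_i$ are purely inseparable of degree $p^2$. So the $\Phi_i$ are
invertible on real divisors, preserve intersection numbers, and permute the rays
spanned by irreducible curves. The operator $\Phi_i$ multiplies $d_i$ by $p$ and
divides the other degree by $p$. In particular the divisors $Z_a=\Phi_1^aC$,
$a\in\Z$, have distinct supports.

For $a\geq1$, the number $C\cdot\phi_{1*}^aC$ is the length of the scheme
$$I_a=\{(P',P)\in\tC\times\tC:\ f(P')=\phi_1^af(P)\}.$$
Since $\phi$ is the identity on $S$, this scheme contains a diagonal copy of
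$f_1^*S$, of length $(p-1)\lambda e_1$. Therefore
$$\epsilon_a:=Z_0\cdot Z_a-(p-1)p^{-|a|}\lambda e_1\geq0\qquad(a\neq0).$$
Adjunction gives $C^2+(2g_X-2)(e_1+e_2)\geq2g(\tC)-2$. By the Riemann--Hurwitz
formula for $f_2$ and for $f_1$,
\begin{equation}\label{adj}
\epsilon_0:=C^2+2\lambda e_1\geq r_2+c_\infty e_1,\qquad C^2\geq-2\lambda e_2 .
\end{equation}

Let $b_a=\max(0,1-|a|/L)$ and $Y=\sum b_aZ_a$. Because
$\sum_{j\geq1}(p-1)p^{-j}=1$, we have
$$Y^2=\sum_{a,a'}b_ab_{a'}\epsilon_{a-a'}
-\lambda e_1\sum_{j\geq1}(p-1)p^{-j}\sum_a(b_a-b_{a+j})^2 .$$
Here $\sum_a(b_a-b_{a+j})^2\leq2j^2/L$, and
$\sum_j(p-1)p^{-j}j^2=p(p+1)/(p-1)^2\leq3$. Also $d_i(Y)\leq p^Le_i/2$, so
$2d_1(Y)d_2(Y)\leq\lambda e_1/L$. We obtain
\begin{equation}\label{null}
\langle Y,Y\rangle+\epsilon_0+\epsilon_1\leq\beta ,
\end{equation}
and the three terms on the left are nonnegative. Part (1) follows from
(\ref{adj}), (\ref{null}) and $r_1=r_2-(2g_X-2)(e_1-e_2)$. In particular
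$e_1\leq2e_2$, and so $\langle C,C\rangle\leq3\lambda e_2$.

Let $Z'=\Phi_2^{-1}C$. Counting supersingular points in the second factor gives
$C\cdot Z'\geq(p-1)\lambda e_2/p\geq\frac23\lambda e_2$. If $Z'$ were proportional
to no $Z_a$, we would have $Y\cdot Z'\geq\frac23\lambda e_2$. But by
Cauchy--Schwarz,
$$Y\cdot Z'\leq p^{L+1}e_1e_2+\sqrt{\beta\,\langle C,C\rangle}
\leq\bigl(2p^{1-2L}+\sqrt{42/L}\bigr)\lambda e_2<\tfrac23\lambda e_2 .$$
So $Z'$ is proportional to some $Z_a$, and the ratio $d_1/d_2$ shows that $a=1$.
Hence $(\phi\times\phi)(C)=C$, which is (2).

Finally, let $\phi_C$ be the Frobenius of $\tC$ over $\F_{p^2}$. For
$P\in f_2^{-1}(S)$ the point $(\phi_CP,P)$ lies on $I_1$. It lies on the diagonal
copy of $f_1^*S$ only if $P$ is rational and $f_1(P)\in S$. The length of $I_1$
exceeds that of this copy by $p\epsilon_1\leq p\beta$. This proves (3).
\end{proof}

\subsection{Divisors of small degree are negative}

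\begin{lem}\label{neg}
Let $k$ have characteristic $0$. Let $Z\neq0$ be an effective integral divisor
on $X\times X$ containing no fiber, with $d_2(Z)\leq\lambda/(25p)$. Then $Z^2<0$.
\end{lem}

\begin{proof}
Put $d=d_2(Z)$. Given a smooth projective curve $B$ and maps
$y_1,\dots,y_d:B\to X$, let $Y\subset X\times B$ be the sum of their graphs and
put $e=\sum\deg y_i$. We claim that
\begin{equation}\label{robust}
\langle Y,Y\rangle\geq\lambda e/36 .
\end{equation}
This suffices. After a finite base change in the second factor $Z$ becomes such
a $Y$, so $Z^2\leq d_1(Z)(2d-\lambda/36)<0$.

The graphs of $y$ and $y'$ pair to $\deg y+\deg y'-\deg(y,y')^*\cO(\Delta)$, and
$\lambda\deg y=\deg y^*\omega$. So (\ref{robust}) asserts that a certain
$\mathbb Q$-line bundle on $X^d$ is nef, and this bundle extends over the smooth
model at $p$. Nefness on the geometric special fiber implies nefness on the
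geometric generic fiber. It is therefore enough to prove (\ref{robust}) over
$\overline\F_p$.

Constant maps contribute to neither side, so discard them. Let $W$ be the sum,
without repetition, of the graphs of those maps $\phi y_i$ which do not occur
among the $y_j$. Then $W$ and $Y$ have no common component. For each $i$, the
divisor $W$ contains the graph of $\phi^ay_i$ for some $a\geq1$, and this graph
meets that of $y_i$ along $y_i^*S$. Thus $Y\cdot W\geq(p-1)\lambda e$.

We also have $d_1(W)\leq p^2e$, $d_2(W)\leq d$ and $W^2\geq-2\lambda d_1(W)$. Hence
$$\langle W,W\rangle\leq4p^2\lambda e,\qquad
-\langle Y,W\rangle\geq(p-1)\lambda e-(p^2+1)de\geq\tfrac12(p-1)\lambda e .$$
Cauchy--Schwarz gives
$\langle Y,Y\rangle\geq(p-1)^2\lambda e/(16p^2)\geq\lambda e/36$.
\end{proof}

\subsection{Conclusion of the proof in characteristic $0$}\label{zero}
Let $C\subset X\times X$ be irreducible and not a fiber, with
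$d_2(C)\leq p^{-600}\lambda$. We must show that $C$ is special. Consider the Hecke
correspondence
$$T(E,\alpha)=\sum_\Lambda\bigl(E/\Lambda,\ p^{-1}\alpha\bmod\Lambda\bigr),$$
where $\Lambda$ runs over the $p^2+p$ cyclic subgroups of order $p^2$. If $E$ has
good ordinary reduction, one of these subgroups reduces to $\ker F_E^2$, another
$p-1$ reduce to $E[p]$, and the rest reduce to the \'etale subgroup. So $T$
reduces modulo $p$ to $\phi+\phi^t+(p-1)\Delta$. Let $T_i$ be the action of $T$ on
divisors of $X\times X$ through the $i$-th factor. On the special fiber,
$$T_i=p(\Phi_i+\Phi_i^{-1})+p-1 .$$

Reduce $C$ along a valuation of $k$ with residue characteristic $p$. Apply
Proposition \ref{dv}(2), with $L=200$, to the separable models of the components
that are not fibers, exchanging the factors if necessary. These components are
defined over $\F_{p^2}$, so $\Phi_1\Phi_2$ fixes them. It also fixes the numerical
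classes of the fibers. Hence $T_1C$ and $T_2C$ are numerically equivalent on the
special fiber, and therefore over $k$.

Remove the common part of $T_1C$ and $T_2C$. This leaves effective divisors
$Z\equiv Z'$ with no common component, so $Z^2=Z\cdot Z'\geq0$. They contain no
fiber, and $d_2(Z)\leq(p^2+p)p^{-600}\lambda$. By Lemma \ref{neg} they vanish.
Thus
$$T_1C=T_2C .$$

It follows that if $(x,y)$ is a geometric generic point of $C$ and $x'\in T(x)$,
then $(x',y')\in C$ for some $y'$ with $y\in T(y')$. Let $E_1,E_2$ be the two
elliptic curves over $k(C)$, and let $C_0$ be the image of $C$ in the
$(j,j')$-plane. Iterating, we find infinitely many points
$$\bigl(j(E_1/\Lambda_1),\,j(E_2/\Lambda_2)\bigr)\in C_0$$
with $\Lambda_i$ cyclic of $p$-power order. As $C_0$ is not a fiber, the order of
$\Lambda_2$ is unbounded.

Suppose that $E_1$ and $E_2$ are not geometrically isogenous. Then the image of
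the Galois group of $k(C)$ in $SL_2(\Z_p)^2$ is open. Indeed, over $\mathbb C$ the
monodromy group is Zariski dense in $SL_2\times SL_2$: otherwise Goursat's lemma
makes the two local systems isomorphic on a finite cover, and the theorem of the
fixed part \cite{De} gives an isogeny.

The Galois elements acting trivially on $E_1[p^\infty]$ therefore act on
$E_2[p^\infty]$ through a subgroup of some finite index $\iota$. They fix
$\Lambda_1$, and move $\Lambda_2$ through at least $|\Lambda_2|/\iota$ subgroups.
The corresponding quotients have distinct $j$-invariants, since $E_2$ has no
complex multiplication. So the first projection of $C_0$ has fibers of unbounded
size, which is absurd. This proves Theorem \ref{full} in characteristic $0$.
\qed

\subsection{Exceptional points}\label{exc}
For the rest of this section $k$ has characteristic $p$. We take $c=p^{-3L}$,
where $L=L(p)\geq200$ will be chosen later. By \S\ref{ss}, it suffices to show
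that a curve $C$ satisfying the hypotheses of Proposition \ref{dv} is special.
Such a curve is defined over $\F_{p^2}$, so we may assume $k=\overline\F_p$. Put
$K=\F_{p^2}(\tC)$, and let $E_i/K$ be the pullback of the universal curve by
$f_i$.

Call $P\in\tC(k)$ {\bf regular} if both $f_i$ are \'etale at $P$, neither $f_i(P)$
is a cusp, and one of the following holds:
\begin{itemize}
\item both $f_i(P)$ are ordinary;
\item both $f_i(P)$ are supersingular, and $P$ is $\F_{p^2}$-rational.
\end{itemize}
Call the other points {\bf exceptional}. Let $m_i(P)$ and $r_i(P)$ be the
multiplicities of $P$ in $f_i^*S$ and in the different of $f_i$, and put
$$\wt(P)=1+m_1(P)+m_2(P)+r_1(P)+r_2(P).$$

By Proposition \ref{dv}, the number of regular supersingular points is at least
$$(p-1)\lambda e_2-r_2-p\beta-r_1-r_2\ \geq\ (p-1)\lambda e_1-3p\beta .$$
So the exceptional points contribute at most $3p\beta$ to each $\deg f_i^*S$.
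Every exceptional point is ramified, cuspidal or supersingular for some $f_i$.
Hence
\begin{equation}\label{few}
\sum_{P\ \mathrm{exceptional}}\wt(P)=O_p(\lambda e_1/L).
\end{equation}

\begin{lem}\label{const}
Given $\mu>0$, the following holds once $L$ is large in terms of $p$ and $\mu$.
Suppose $h\in K$ has no pole at regular points, and a pole of order at most
$\mu\wt(P)$ at each exceptional point $P$. Then $h$ is constant.
\end{lem}

\begin{proof}
A nonconstant $h\in K$ satisfies
$$(p^2+1)\deg h\geq\#\tC(\F_{p^2})\geq(p-1-21p/L)\lambda e_1 .$$
For large $L$ this contradicts (\ref{few}).
\end{proof}

\subsection{Serre--Tate classes}
Let $K^s$ be a separable closure of $K$. Write
$\cK=\varprojlim K^{s\times}/(K^{s\times})^{p^n}$ additively. It is a torsion-free
$\Z_p$-module, and $\dlog$ embeds $\cK/p\cK$ in the differentials of $K^s$.

The curves $E_i$ are ordinary. Let $\rho_i:\operatorname{Gal}(K^s/K)\to\Z_p^\times$
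be the character on the Tate module of the \'etale quotient of $E_i[p^\infty]$.
A generator of this module presents $E_i[p^\infty]$, over $K^s$, as an extension
of $\mathbb Q_p/\Z_p$ by $\mu_{p^\infty}$. Let $q_i\in\cK$ be its class. It depends
quadratically on the generator, so
\begin{equation}\label{gal}
\tau q_i=\rho_i(\tau)^2q_i\qquad(\tau\in\operatorname{Gal}(K^s/K)).
\end{equation}
We shall see in (\ref{ihara}) that $\dlog q_i\neq0$. Put
$$\xi_0=\dlog q_2/\dlog q_1,\qquad h_0=\xi_0^{p-1}\in K .$$

Suppose next that, for some $n\geq1$,
\begin{equation}\tag{$*_n$}
q_2=\gamma\,(q_1+p^nv),\qquad\gamma\in\Z_p^\times,\quad v\in\cK .
\end{equation}
By (\ref{gal}), $(\rho_2^2-\rho_1^2)(\tau)\,q_1=p^n(\tau v-\rho_2(\tau)^2v)$. Since
$q_1\notin p\cK$, this gives
\begin{equation}\label{rho}
\rho_1^2\equiv\rho_2^2\pmod{p^n},
\end{equation}
and $\tau v\in\rho_2(\tau)^2v+\Z_pq_1$. So Galois translates
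$\xi_n=\dlog v/\dlog q_1$ by elements of $\F_p$. With $\wp(x)=x^p-x$, we get
$$h_n=\wp(\xi_n)\in K .$$

\begin{prop}\label{poles}
There is $\mu=\mu(p)$, independent of $n$ and $L$, such that $h_0$, and $h_n$
whenever $(*_n)$ holds, satisfy the hypothesis of Lemma \ref{const}.
\end{prop}

The proof is local, and occupies the next two subsections.

\subsection{Dieudonn\'e modules}
Fix $P\in\tC(k)$. Let $\F=\F_{p^2}$ if $P$ is regular and supersingular, and
$\F=k$ otherwise. Let $t$ be a local parameter at $P$ defined over $\F$, and embed
$K^s$ in $\F((t))^s$. Put $R=W(\F)[[t]]$, with the Frobenius lift $\sigma$ given by
$\sigma t=t^p$. Let $\cO$ be the $p$-adic completion of $R[1/t]$, and $\cO^s$ the
completion of its maximal unramified extension. Both $\sigma$ and $d$ extend to
$\cO^s$ and commute with the Galois action.

The contravariant Dieudonn\'e module of $E_i[p^\infty]$ over $\cO$ is free of rank
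two, with a Frobenius and a connection \cite{BBM}. We use bases whose second
vector spans the Hodge filtration modulo $p$. In such a basis Frobenius has
matrix $U\operatorname{diag}(1,p)$ with $U$ invertible, and the connection has a
matrix $A$ of $1$-forms. The changes of basis are the units of the ring $J$ of
matrices
$$M=\mat{x}{py}{z}{w}.\qquad\text{Put}\quad
\ts M=\mat{\sigma x}{\sigma y}{p\,\sigma z}{\sigma w}.$$
We call $x,y,z,w$ the {\bf coordinates} of $M$. A change of basis acts by
$$(U,A)^M=\bigl(M^{-1}U\,\ts M,\ M^{-1}dM+M^{-1}AM\bigr).$$
Modulo $p^n$, this depends only on $M$ modulo $p^nJ$. We need two standard
descriptions of the module \cite{BBM,Ka}.

\smallskip
(a) {\it Normal form.} Consider an extension of $\mathbb Q_p/\Z_p$ by
$\mu_{p^\infty}$ with class $q$, and lift $q$ to an element $\tilde q$ of the
$p$-adic completion of $\cO^{s\times}$. With the appropriate sign convention, its
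module has a basis, adapted to the extension, in which
$$U=\mat1\ell01,\quad A=\mat0\eta00,\qquad
\ell=\frac1p\log\frac{\sigma\tilde q}{\tilde q^{\,p}},\quad\eta=\dlog\tilde q .$$
For $q$ in the field this is the crystal of the $1$-motive $[\Z\to\mathbb G_m]$,
and the general case follows by passing to the limit. The pair $(\ell,\eta)$ is
$\Z_p$-linear in $\tilde q$.

\smallskip
(b) {\it Integral form.} The module of $E_i$ has a basis in which
$U_i\in GL_2(R)$ and $A_i\in M_2(R)\,dt/t$. At a point of good reduction use the
crystal over $R$; then $A_i\in M_2(R)\,dt$. At a cusp apply (a) to the Tate
parameter. Modulo $p$, the entry $(U_i)_{11}$ is the Hasse invariant, of order
$m_i(P)$, and $(A_i)_{12}$ is the Kodaira--Spencer form. The order $\kappa_i$ of
the latter relative to $dt/t$ is at most $1+r_i(P)$. At regular points
$\kappa_i=1$.

\smallskip
Let $Q\in J(\cO^s)^\times$ carry a pair $(U,A)$ to normal form. Let $x,y,z,w$ be
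its coordinates, and put $\delta=\det Q$. Comparing entries and determinants
gives
\begin{equation}\label{three}
\begin{gathered}
x=U_{11}\,\sigma x+p\,U_{12}\,\sigma z,\qquad\delta=\det U\cdot\sigma\delta,\\
\delta A_{12}=x^2\eta+p\,(y\,dx-x\,dy).
\end{gathered}
\end{equation}
Modulo $p$, therefore,
\begin{equation}\label{ihara}
x^{1-p}=U_{11},\qquad(\dlog q)^{p-1}=A_{12}^{p-1}\,U_{11}^2/\det U .
\end{equation}
With (b), this shows that $\dlog q_i\neq0$. It also proves Proposition
\ref{poles} for $h_0$, since $m_1(P)=m_2(P)$ at regular points.

\subsection{The poles of $h_n$}
Assume $(*_n)$.

\smallskip
{\it Step 1: an isomorphism modulo $p^n$ over $\cO$.}
As $p$ is odd, (\ref{rho}) shows that $\rho_2/\rho_1$ is congruent modulo $p^n$ to
a character $\chi$ with $\chi^2=1$. We first make $\chi$ trivial on the Galois
group of $\F((t))$. At a regular ordinary point it is already trivial. At an
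exceptional point we replace $t$ by $\sqrt t$, which only doubles $m_i$ and
$\kappa_i$. At a regular supersingular point both Hasse invariants have simple
zeros, so $\chi$ is unramified by the first formula in (\ref{ihara}). There we
twist $E_2$ by $\chi$. This does not change $h_n$, and the Frobenius of each
special fiber is still $\pm p$.

Choose $Q_i\in J(\cO^s)^\times$ carrying $(U_i,A_i)$ to a normal form with entries
$(\ell_i,\eta_i)$. Choose the lifts compatibly with $(*_n)$, and multiply the
first basis vector for $E_2$ by $\gamma$. Then
\begin{equation}\label{close}
\ell_2\equiv\ell_1\pmod{p^n},\qquad\eta_2=\eta_1+p^n\dlog\tilde v .
\end{equation}
An element $\tau$ of the local Galois group preserves the extension structure.
So
$$Q_i^{-1}\tau(Q_i)=\mat{\rho_i(\tau)^{-1}}{p\theta_i}{0}{\rho_i(\tau)}$$
for some $\theta_i\in\cO^s$. This matrix carries the normal form to its
$\tau$-conjugate, whence
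$$\sigma\theta_i-p\theta_i=\rho_i(\tau)^{-1}\tau\ell_i-\rho_i(\tau)\ell_i .$$
The right sides agree modulo $p^n$, and $\sigma-p$ is injective on $\cO^s/p^n$. So
$\theta_1\equiv\theta_2$ modulo $p^n$. Thus $Q_2Q_1^{-1}$ is Galois invariant
modulo $p^nJ$, and is congruent to some $M\in J(\cO)^\times$. By (\ref{close}),
\begin{equation}\label{gauge}
MU_1\equiv U_2\,\ts M,\qquad dM+A_2M\equiv MA_1\pmod{p^n}.
\end{equation}

\smallskip
{\it Step 2: the poles of $M$.}
Let $\nu\geq0$ be the largest order of a pole among the coordinates $x,y,z,w$ of
$M$, viewed in $\cO/p^n=W_n(\F)((t))$. We may choose $M$ so that its coordinates
lie in $t^{-\nu}R$. By the first congruence in (\ref{gauge}), $\ts M$ has poles of
order at most $\nu$ modulo $p^n$. Hence $x$, $y$, $w$ and $pz$ have poles of order
at most $\nu/p$ modulo $p^n$. The upper left entry of the second congruence reads
\begin{equation}\label{entry}
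(A_2)_{12}\,z\equiv-dx-(A_2)_{11}\,x+x\,(A_1)_{11}+py\,(A_1)_{21}.
\end{equation}
Now $(A_2)_{12}\in(t^{\kappa_2}R^\times+pR)\,dt/t$. So $t^{\kappa_2}z$ has a pole of
order at most $\nu/p$ modulo $p^n$. It follows that $\nu\leq\kappa_2+\nu/p$, and
$$\nu\leq3\kappa_2/2 .$$
The point is that this bound does not involve $n$.

At a regular point we get $\nu\leq1$, so $x,y,w,pz$ have no pole modulo $p^n$.
There $A_i\in M_2(R)\,dt$ and $(A_2)_{12}\in R^\times dt$, so (\ref{entry}) shows
that $z$ has none either. Thus $\nu=0$ at regular points.

Taking determinants in (\ref{gauge}) shows that $\det M$ has order $0$ modulo $p$.
So $M^{-1}$ has poles of order at most $\nu$ modulo $p$, and $M\in J(R)^\times$ at
regular points.

\smallskip
{\it Step 3: a formula for $h_n$.}
Put $(U,A)=(U_1,A_1)$ and $(U',A')=(U_2,A_2)^M$. These pairs are congruent modulo
$p^n$. They are carried to normal form by $Q=Q_1$ and $Q'=M^{-1}Q_2$, whose
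coordinates are congruent modulo $p^n$. For a quantity $a$ attached to the first
pair, with counterpart $a'$, write
$$\partial a=(a'-a)/p^n\bmod p .$$
Then $\partial$ obeys the Leibniz rule, $\partial(\sigma a)=(\partial a)^p$, and
$\partial(pa)=0$. By (\ref{close}), $\partial\eta/\eta=\xi_n$. Apply $\partial$ to
the three equations (\ref{three}), where $x$ is again the first coordinate of
$Q$. We find
$$\wp\Bigl(\frac{\partial x}{x}\Bigr)=-\frac{\partial U_{11}}{U_{11}},\qquad
\wp\Bigl(\frac{\partial\delta}{\delta}\Bigr)=-\frac{\partial\det U}{\det U},\qquad
\xi_n=\frac{\partial A_{12}}{A_{12}}+\frac{\partial\delta}{\delta}
-2\,\frac{\partial x}{x}.$$
Consequently
\begin{equation}\label{h}
h_n=\wp\Bigl(\frac{\partial A_{12}}{A_{12}}\Bigr)
-\frac{\partial\det U}{\det U}+2\,\frac{\partial U_{11}}{U_{11}} .
\end{equation}

We have $U'-U=M^{-1}(U_2\ts M-MU_1)$ and $A'-A=M^{-1}(dM+A_2M-MA_1)$. So
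$\partial U$ has poles of order at most $(p+1)\nu$, and $\partial A$ has poles of
order at most $2\nu$ relative to $dt/t$. By (\ref{h}) and Step 2, the pole of
$h_n$ has order $O_p(\nu+\kappa_1+m_1)=O_p(\wt(P))$. At a regular ordinary point,
$\partial U$ and $\partial A/dt$ are integral while $U_{11}$ and $A_{12}/dt$ are
units, so $h_n$ has no pole.

\smallskip
{\it Step 4: regular supersingular points.}
Here only the last term of (\ref{h}) can have a pole, and $U_{11}$ has a simple
zero modulo $p$. Set $t=0$. Then $U$ and $U'$ describe the Dieudonn\'e modules of
the two special fibers over $W(\F_{p^2})$. On each of them the square of Frobenius
is the scalar $\pm p$. Its lower left entry vanishes, so
$$U_{21}\,\sigma U_{11}+p\,U_{22}\,\sigma U_{21}=0,$$
and likewise for $U'$. At $t=0$ we have $U_{11}\equiv0$ modulo $p$, so $U_{21}$ is
a unit. Applying $\partial$ gives $U_{21}(\partial U_{11})^p=0$. Thus
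$\partial U_{11}$ vanishes at $t=0$, and $h_n$ has no pole. This proves
Proposition \ref{poles}. \qed

\subsection{Conclusion of the proof in characteristic $p$}
Choose $L$ so that Lemma \ref{const} holds for the constant $\mu(p)$ of
Proposition \ref{poles}. Then $h_0$ is constant, and so is $h_n$ whenever $(*_n)$
holds. Hence the corresponding $\xi_n$ lies in $k$. Its numerator and denominator
are fixed by the Cartier operator, which is $p^{-1}$-linear. So in fact
$\xi_n\in\F_p$.

For $n=0$ this gives $(*_1)$. For $n\geq1$ it gives $v\in\Z q_1+p\cK$, and so
$(*_{n+1})$. Thus $(*_n)$ holds for all $n$, and $\rho_1^2=\rho_2^2$ by (\ref{rho}).

After a quadratic twist of $E_2$ we have $\rho_1=\rho_2$. At each place of good
ordinary reduction the two curves then have the same unit root of Frobenius, and
hence the same trace. By the Chebotarev theorem their $\ell$-adic representations
have the same semisimplification. By Zarhin's semisimplicity and isogeny theorems
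\cite{Za}, they are isogenous. So $C$ is special. This completes the proof of
Theorems \ref{full} and \ref{main}. \qed

\section{Applications and remarks}

\subsection{The Galois image of a pair of elliptic curves}
The following bound involves the height of only one of the two curves, and does
not involve the base.

\begin{cor}\label{index}
Let $E,E'$ be non-isotrivial elliptic curves over $k(B)$ which are not
geometrically isogenous. The image of Galois in
$\prod_{\ell\neq p}SL_2(\Z_\ell)^2$ has index at most $48c^{-1}\deg j_E$, where $c$
is the constant of Theorem \ref{full}.
\end{cor}

\begin{proof}
Let $N\geq12$ be prime to $p$. Let $H$ be the image of Galois in $G\times G$, and
$\widetilde B\to B$ the corresponding cover. It maps onto a non-special curve in
$X\times X$, and its degree over the first factor is $|H|\deg j_E/|G|$. By Theorem
\ref{full} this exceeds $c|G|/12$. So $H$ has index at most $12c^{-1}\deg j_E$.
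Passing to $SL_2(\Z/N)^2$ costs a factor of at most $4$.
\end{proof}

\subsection{Isomorphic torsion: proof of Theorem \ref{fm}}\label{pfm}
In this subsection implied constants are absolute. We may assume $N\geq12$.

Let $H\subset G$ be the image of Galois acting on $E[N]$, and $\widetilde B\to B$
the corresponding cover. A basis of $E[N]$ gives a basis of $E'[N]$, and we
rescale one vector of the latter to correct its Weil pairing. We obtain an
$H$-equivariant map $\widetilde B\to X\times X$. In characteristic $p$, remove
powers of $F$ so that both coordinates are separable. On each factor, $H$ acts
through its inclusion in $G$, up to conjugation by $GL_2(\Z/N)$.

Let $C$ be the image and $e=\max(d_1(C),d_2(C))$. Theorem \ref{full} gives
$e>c\lambda$. The curve $\tC/H$ is dominated by $B$, so it has genus at most $g$.
Let $r$ be the degree of the different of $\tC\to\tC/H$. The Riemann--Hurwitz
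formula, applied twice, gives
\begin{equation}\label{rh}
e\lambda\leq2g(\tC)-2\leq|H|(2g-2)+r .
\end{equation}

Let $H_z$ be the stabilizer of a point $z=(x,y)\in X\times X$, and $m_z$ the
multiplicity of $C$ there. We claim that
\begin{equation}\label{ram}
r\ll\sum_{H_z\neq1}|H_z|\,m_z .
\end{equation}
Let $P\in\tC$ lie over $z$, and let $\tau\neq1$ fix $P$. The contribution of
$\tau$ to the different at $P$ is at most $\operatorname{ord}_P(\tau u-u)$, where
$u$ is a local parameter on $X$ at either $x$ or $y$. On $X$, the order of
$\tau u-u$ is bounded. Indeed it is $1$, except at supersingular points in
characteristic $3$, where the local action does not depend on $N$. So the
contribution is at most a constant times the multiplicity of the branch $P$. This
proves (\ref{ram}).

By adjunction and the Hodge index theorem,
$$\sum_zm_z(m_z-1)\leq2p_a(C)\leq2e^2+4\lambda e+2\ll e^2/c .$$
Hence, for every finite set $\Sigma$ of points,
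\begin{equation}\label{mult}
\sum_{z\in\Sigma}m_z\ll|\Sigma|+e\sqrt{|\Sigma|/c}\,.
\end{equation}
It remains to count the points $z=(x,y)$ with $H_z\neq1$.

Suppose first that $x$ is not a cusp. There are $O(N^3)$ possibilities for $x$,
and each has a stabilizer of bounded order. An element $\tau\neq1$ of it comes
from an automorphism of an elliptic curve other than $\pm1$. Such an automorphism
generates a maximal quadratic order, so it is not scalar modulo any prime
dividing $N$. The centralizer of $\tau$ in $G$ therefore has order $O(N^2)$. This
bounds the number of fixed points of $\tau$ in each $G$-orbit, and at most three
orbits contain fixed points. So there are $O(N^5)$ points $z$ of this kind.

Suppose now that $x$ is a cusp. The cusps correspond to primitive vectors in
$(\Z/N)^2$ up to sign, and their stabilizers in $G$ are cyclic of order $N$. So
$H_z$ is determined by $x$ and by its order $h$, which divides $N$. A generator is
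conjugate to $\left(\begin{smallmatrix}1&N/h\\0&1\end{smallmatrix}\right)$. It
fixes at most $N^2/h$ cusps. It fixes no other point, since automorphisms other
than $\pm1$ have trace $0$ or $\pm1$. So for each $h>1$ there are at most $N^4/h$
points $z$ of this kind.

From (\ref{ram}) and (\ref{mult}) we get
$$r\ll N^5+\frac{eN^{5/2}}{\sqrt c}
+\sum_{h\mid N}\Bigl(N^4+\frac{eN^2\sqrt h}{\sqrt c}\Bigr)
\ll e\lambda\Bigl(\frac1{cN}+\frac1{\sqrt c\,N^{1/4}}\Bigr).$$
Thus there is $N_0\ll c^{-2}$ such that $r\leq e\lambda/2$ for $N\geq N_0$. Since
$|H|\leq12\lambda$, inequality (\ref{rh}) then gives
$$c\lambda<e\leq48(g-1).$$
As $\lambda\asymp N^3$, we have $N^3\ll c^{-6}(g+1)$ in all cases. \qed

\smallskip
In particular $g\geq2$ once $N\geq N_0$. This is the analogue in odd
characteristic of the conjecture of Kani and Schanz \cite{KS} on rational and
elliptic curves in modular diagonal quotient surfaces, for large level. Over
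$\mathbb C$, and for large prime level, it was proved in \cite{BT}.

\subsection{Sharpness, and what remains}\label{sharp}
The graph of the function $j+1$ on $X_\Gamma$ is a non-special curve in
$X_\Gamma\times X(1)$, of degree $D_\Gamma$ over $X(1)$. So Theorem \ref{main} is
sharp up to the constant.

For Theorem \ref{fm}, fix elliptic curves $E,E'$ over $k(t)$ with $j$-invariants
$t$ and $t+1$. They are not geometrically isogenous. The symplectic isomorphisms
$E[N]\to E'[N]$ form a cover of the $t$-line of degree less than $N^3$. Its branch
points lie in a fixed finite set, and wild inertia acts through a fixed finite
quotient. A component $B$ of this cover therefore has genus $O(N^3)$, and
$E[N]\cong E'[N]$ over $k(B)$. So the least genus of a curve carrying such a pair
has exact order $N^3$, for $N$ prime to $p$.

Three questions are not settled here. The first is the case of characteristic
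$2$. The second is whether the constants can be made independent of $p$. The third
is whether the genus in Theorem \ref{fm} can be replaced by the gonality.

\end{document}
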